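\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\W{{\mathcal W}}
\def\ch{{\mathrm{ch}}}
\def\wind{{\mathrm{wind}}}
\def\del{{\partial}}

\begin{document}

\title[Reducible surgeries and the two summands conjecture]{Reducible surgeries, genus bounds, \\ and the two summands conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Dehn surgery along a knot in $S^3$ never produces more than two prime summands. This settles the two summands conjecture, a long-standing prediction of the cabling conjecture. The proof rests on a sharp genus bound for surfaces that map to a free product, which we deduce from the cohomology of the moduli space of stable bundles. By way of the great webs of Gordon-Luecke, a surgery with three summands would yield a surface that violates this bound.
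\end{abstract}

\maketitle

\section{Introduction}\label{s: intro}

\subsection{Reducible surgeries.}
Let $K$ be a non-trivial knot in $S^3$, and write $K_p$ for the result of Dehn surgery along $K$ with slope $p$.

How many prime summands can $K_p$ have? Surgery along a cable knot with the cabling slope produces exactly two. The cabling conjecture of Gonz\'alez-Acu\~na and Short predicts that there are no other reducible surgeries \cite{gs}. In particular, it predicts that three summands never occur, an assertion known as the {\em two summands conjecture}.

A good deal is known about a reducible surgery. Gabai showed that $p \ne 0$ \cite{gabai}. Gordon-Luecke showed that $p$ is an integer and that some summand is a lens space \cite{gl:integral, gl:complement}. Greene used correction terms and changemaker vectors to prove the cabling conjecture when every summand is a lens space \cite{greene}. As for the number of summands, work of Howie, Sayari, and Valdez S\'anchez leaves a single possibility \cite{howie:sw, sayari, vs}: if there are more than two, then
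\begin{equation}\label{e: three}
K_p \cong L_1 \,\#\, L_2 \,\#\, Z,
\end{equation}
where $L_1$ and $L_2$ are lens spaces of coprime orders $l_1, l_2 \geq 2$ and $Z$ is a prime homology sphere other than $S^3$. This possibility has been excluded for special classes of knots. Howie and Zufelt bounded the slope in \eqref{e: three} in terms of the bridge number, and Zufelt thereby treated positive braid closures and knots with at most five bridges \cite{howie:three, zufelt}. Meier treated slice knots \cite{meier}. We exclude it for every knot.

\begin{thm}\label{t: main}
Dehn surgery along a knot in $S^3$ produces a manifold with at most two prime summands.
\end{thm}

\begin{cor}\label{c: main}
A reducible surgery along a non-trivial knot in $S^3$ is the connected sum of a lens space and an irreducible manifold. \qed
\end{cor}

\subsection{Genus bounds.}
The difficulty with \eqref{e: three} is that almost nothing is known about $Z$. It need not be an L-space, and the usual combinatorial arguments detect a summand through torsion in its homology. Apart from the case of the Poincar\'e sphere, we use only that $\pi_1(Z)$ is non-trivial, torsion-free, and residually finite. These properties enter through an inequality about free products.

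Let $\Gamma$ be a free product and $w \in \Gamma$. A {\em $w$-surface of degree $n$} is a compact oriented surface $S$, equipped with a map to $K(\Gamma,1)$, with the following properties. Up to conjugacy, each circle of $\del S$ represents either a positive power of $w$ or an element of a free factor. Every component of $S$ contains a circle of the first kind, and the exponents of these circles sum to $n$.

\begin{thm}\label{t: bound}
Let $\Gamma = G * \langle t_1 \rangle * \cdots * \langle t_k \rangle$, where $G$ is residually finite, $k \geq 1$, and each $t_i$ has infinite order. Suppose that $w \in \Gamma$ projects to an element of infinite order in each of the $k+1$ factors. Then every $w$-surface $S$ of degree $n$ satisfies
\begin{equation}\label{e: bound}
-\chi(S) \geq kn.
\end{equation}
\end{thm}

\noindent The bound is attained by the word $w = g t_1 \cdots t_k$, $g \in G$, and the covers of a sphere with $k+2$ holes. Bounds of the form $-\chi(S) \geq n$ go back to Duncan-Howie \cite{dh}; see also \cite{chen}. Heuer has conjectured that in a free group such a bound should grow with the primitivity rank of $w$ \cite{heuer}, and Theorem \ref{t: bound} is in that spirit. We need the case $k=2$, with its exact constant.

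We deduce Theorem \ref{t: bound} from the following extension of Kneser's inequality for maps between surfaces. It asks of the target only that it have the cup product of a surface.

\begin{thm}\label{t: kneser}
Let $X$ be a finite connected 2-complex with a single 2-cell and $H_2(X) \cong \Z$. Suppose that the cup product pairing on $H^1(X;\Q)$ has rank $2g \geq 4$. If a closed, connected, oriented surface of genus $h$ maps to $X$ with degree $n \geq 1$, then
\[ h - 1 \geq n(g-1). \]
\end{thm}

\noindent The proof studies the projective unitary representations of $\pi_1(X)$. The principle that homological information about a word controls its unitary solutions is due to Gerstenhaber-Rothaus \cite{gr}, and Klyachko-Thom extended it from exponent sums to commutators \cite{kt}. It also figures in the recent proof of the Kervaire conjecture \cite{openai}. Here we show that the cup product determines all the intersection numbers on the space of solutions, by adapting the periodicity argument of Jeffrey-Kirwan \cite{jk}. A surface of small genus forces certain Chern classes to vanish, as in Mumford's relations \cite[\S 9]{ab}, and we detect these classes on a Hecke cycle in the sense of Narasimhan-Ramanan \cite{nr}.

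The passage to Theorem \ref{t: main} runs as follows. Given \eqref{e: three}, the method of Gordon-Luecke \cite{gl:complement, gl:tori} yields a {\em great web}: a disk in $S^3$ that meets $K$ in $V$ points of the same sign, and whose boundary crosses the reducing spheres few times. An argument of Hoffman \cite{hoffman} determines where these crossings occur. Zufelt used the same structure in \cite{zufelt}. We drill a core out of each lens space, so that the fundamental group becomes $\pi_1(Z) * \Z * \Z$, and we reassemble the web into a $w$-surface for the class $w$ of the dual knot. It has degree $n = V-1$ and $-\chi \leq 2n-1$, in violation of \eqref{e: bound}.

\subsection{Conventions.}
Homology has integer coefficients and cohomology has rational coefficients unless otherwise indicated. A lens space is neither $S^3$ nor $S^1 \times S^2$. We write $M$ for the exterior of $K$, $K^* \subset K_p$ for the core of the surgery solid torus, and $N(\cdot)$ for a closed regular neighborhood.

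\section{Input from stable bundles}\label{s: input}

In this section we prove Theorem \ref{t: kneser}. After collapsing a maximal tree, $X$ is the presentation complex of a word $v$ in the commutator subgroup of a free group. A skew-symmetric matrix of rank $2g$ has a non-singular principal submatrix of size $2g$. Collapsing the remaining generators is a map of degree one, so we may assume that $X$ has $2g$ generators and a non-degenerate cup product.

Let $C$ be a smooth projective curve of genus $g$, regarded as the presentation complex of the standard relator. Identify the rings $H^*(X)$ and $H^*(C)$ so that the fundamental classes agree, and fix a basis $z_0 = [pt], z_1, \dots, z_{2g}, z_\infty = [X]$ for the rational homology. The constructions that follow apply to both $X$ and $C$.

\subsection{Intersection numbers.}
Regard $v$ as a map $U(N)^{2g} \to SU(N)$. A point $\rho \in U(N)^{2g}$ determines a flat bundle on the 1-skeleton of $X$, and a path in $U(N)$ from $1$ to $v(\rho)$ determines an extension of this bundle over the 2-cell. Inverting $v$ if necessary, we arrange that the degree of the extension is the winding number of the determinant along the path.

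Call $\xi \in \R^N$ {\em generic} if the sum of its coordinates is an integer, while the sum over each proper non-empty subset is not. Put $e(\xi) = \mathrm{diag}(e^{2\pi i \xi_j})$, and let $U_\xi$ be the preimage under $v$ of a small ball about $e(\xi)$ in $SU(N)$. The diagonal torus $T$ acts on $U_\xi$ by conjugation, and the stabilizers consist of scalars. Indeed, $v(\rho)$ has determinant $1$ on any coordinate subspace that $\rho$ preserves. Setting $T_0 = T \cap SU(N)$, we conclude that $U_\xi/T_0$ is an oriented manifold and that
\[ H^*_T(U_\xi) = H^*(U_\xi/T_0)[y], \]
where $y$ is the mean of the standard generators $y_1, \dots, y_N$ of $H^*_T(pt)$.

Assign to $\rho \in U_\xi$ the path $s \mapsto e(s\xi)$, $0 \leq s \leq 1$, followed by the short geodesic to $v(\rho)$. This produces a $T$-equivariant bundle $\E$ on $U_\xi \times X$. Let $\A_N$ be the free graded-commutative $\Q$-algebra on the $y_j$ and on symbols $a_{k,j}$, $k \geq 1$. Map it to $H^*_T(U_\xi)$ by sending $a_{k,j}$ to the slant product $\ch_k(\E)/z_j$. Let $\Theta$ be the equivariant Thom class of the ball, and define
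\[ I^X_\xi : \A_N \to \Q[y], \qquad I^X_\xi(\eta) = \int_{U_\xi/T_0} \eta \cdot v^*\Theta. \]
The integrand has compact support. By Stokes' theorem, $I^X_\xi$ does not depend on the radius of the ball, and it is locally constant on the set of generic $\xi$.

\begin{prop}\label{p: invariance}
There exists a non-zero $\delta \in \Q$ such that $I^X_\xi = \delta^N I^C_\xi$ for all $N$ and all generic $\xi \in \R^N$.
\end{prop}

\begin{proof}
We induct on $N$. When $N = 1$ we have $U_\xi = U(1)^{2g}$ and
\[ \ch(\E) = \exp \Big( y + \sum_{j=1}^{2g} b_j \otimes z_j^* + \xi z_\infty^* \Big), \]
where the $z_j^*$ form the dual basis and the $b_j$ form a basis of $H^1(U(1)^{2g})$. Thus $I^X_\xi$ depends only on the ring $H^*(X)$ and, linearly, on the non-zero number $\int b_1 \cdots b_{2g}$. This defines $\delta$. Now let $N \geq 2$, and set $D_\xi = I^X_\xi - \delta^N I^C_\xi$.

{\em Walls.} We claim that $D_\xi$ depends only on $\sum \xi_j$. It suffices to cross a single wall, at a point $(\xi',\xi'')$ whose two blocks of coordinates $\xi' \in \R^{N'}$ and $\xi'' \in \R^{N''}$ are generic. Cross it along a short segment $\xi(s)$, $-1 \leq s \leq 1$, whose direction is constant on each block. Let $T' = T \cap (SU(N') \times SU(N''))$, and form the oriented orbifold
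\[ W = \{ (\rho,s) \mid \rho \in U_{\xi(s)} \} / T'. \]
The circle of block scalar matrices in $T_0$ acts on $W$, and its fixed points come from the block diagonal $\rho$. We apply the localization formula for a circle action with no fixed points on the boundary \cite{kalkman, gk}. It states that for a compactly supported equivariant class $\alpha$, the integral of $\alpha$ over $\del W / S^1$ is a fixed multiple of the residue of $\int_{W^{S^1}} \alpha / \mathrm{eu}(\nu)$, where $\mathrm{eu}(\nu)$ is the Euler class of the normal bundle.

Let $\mathbf{e} = \prod (y_i - y_j)$, the product over $i$ in the first block and $j$ in the second. Then $\mathrm{eu}(\nu) = \mathbf{e}^{2g}$. On the fixed set, $\E$ is the direct sum of the bundles for the two blocks. The pullback of the Thom class restricts there to the product of $\mathbf{e}$, the pullbacks of the Thom classes for the two blocks, and the Thom class of the point $s = 0$. Therefore,
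\[ I^X_{\xi(1)}(\eta) - I^X_{\xi(-1)}(\eta) = \kappa \cdot \mathrm{Res} \; (I^X_{\xi'} \otimes I^X_{\xi''}) \big( \bar\eta \cdot \mathbf{e}^{1-2g} \big). \]
Here $\kappa$ does not depend on $X$, and $\bar\eta$ results from substituting $a_{k,j} \otimes 1 + 1 \otimes a_{k,j}$ for $a_{k,j}$. We expand $\mathbf{e}^{-1}$ in negative powers of $y' - y''$, the difference between the means of the two blocks, and take the residue in this variable. By induction, the right side is $\delta^N$ times its counterpart for $C$. The claim follows. Fix the sum $\sum \xi_j$ and write $D = D_\xi$.

{\em Periodicity.} Adding $(1,-1,0,\dots,0)$ to $\xi$ leaves $U_\xi$ unchanged and alters the paths by a loop in $T$. Its only effect on our classes is to add $e^{y_1} - e^{y_2}$ to $\ch(\E)/[X]$. Hence $D \circ \exp(\theta) = D$, where $\theta$ is the derivation of $\A_N$ that sends $a_{k,\infty}$ to $(y_1^{k-1} - y_2^{k-1})/(k-1)!$ and kills the other generators. Since $\theta$ is locally nilpotent, it has the same image as $\exp(\theta) - 1$, so $D \circ \theta = 0$. Write $\theta = (y_1 - y_2)\theta'$. The derivation $\theta'$ is locally nilpotent and $\theta'(a_{2,\infty}) = 1$, so $\theta'$ is surjective. Thus $D$ vanishes on the ideal $(y_1 - y_2)$.

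{\em Symmetry.} Let $\sigma$ transpose the first two coordinates. Conjugation by its permutation matrix carries $U_\xi$ to $U_{\sigma\xi}$ and respects the bundles. It preserves the orientations of $U(N)^{2g}$ and $SU(N)$ and reverses that of $T_0$. Hence $D(\sigma \eta) = -D(\eta)$, where $\sigma$ acts on $\A_N$ by exchanging $y_1$ and $y_2$. But $\sigma\eta - \eta$ lies in the ideal $(y_1 - y_2)$, so $D = 0$.
\end{proof}

Now take $\xi = (1/N, \dots, 1/N)$, which is generic, and let $R_X = v^{-1}(e^{2\pi i/N})$. This is a compact $U(N)$-space, and we use \v{C}ech cohomology for it. Over $R_X \times X$ the bundle $\E$ is $U(N)$-equivariant, and along $X$ it has degree one and flat projectivization.

We recall what is known in the case of $C$ \cite{ns}, \cite[\S 9]{ab}. The point $e^{2\pi i/N}$ is a regular value, so $I^C_\xi$ is integration over the closed manifold $R_C/T_0$. The homotopy quotient of $R_C$ by $U(N)$ classifies families of stable bundles of rank $N$ and degree one on $C$. Finally, the classes $a_{k,j}$ generate $H^*_{U(N)}(R_C)$, so $\A_N$ surjects onto $H^*_T(R_C)$.

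\begin{cor}\label{c: transfer}
If a polynomial $\eta$ in the $a_{k,j}$ vanishes in $H^*_{U(N)}(R_X)$, then it vanishes on the base of every family of stable bundles of rank $N$ and degree one on $C$.
\end{cor}

\begin{proof}
By continuity, $\eta$ vanishes on $U_\xi$ once the ball is small enough. Hence $I^X_\xi(\eta\eta') = 0$ for all $\eta' \in \A_N$, and by Proposition \ref{p: invariance} the same holds for $I^C_\xi$. Poincar\'e duality on $R_C/T_0$ shows that $\eta$ vanishes in $H^*_T(R_C)$, which contains $H^*_{U(N)}(R_C)$ as a subring.
\end{proof}

\subsection{A Chern class.}

\begin{proof}[Proof of Theorem \ref{t: kneser}]
Let $\phi: \Sigma \to X$ be the given map. Fix $N > n$ and a complex structure on $\Sigma$, with canonical bundle $\omega_\Sigma$. The flat connections on the projectivization of $\phi^*\E$, together with a $U(N)$-invariant family of unitary connections on its determinant, make $\phi^*\E$ into a continuous equivariant family of holomorphic bundles on $\Sigma$ parametrized by $R_X$. These bundles are projectively unitarily flat, hence semistable, and they have degree $n > 0$. By Serre duality, $H^1(\Sigma; \phi^*\E \otimes \omega_\Sigma) = 0$. Therefore, the spaces $H^0(\Sigma; \phi^*\E \otimes \omega_\Sigma)$ form an equivariant vector bundle on $R_X$ of rank $N(h-1) + n$. By the index theorem for families \cite{as}, its Chern character is
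\begin{equation}\label{e: ch}
n \cdot \ch(\E)/[X] + (h-1) \cdot \ch(\E)/[pt].
\end{equation}
Set $d = n(N-n)(g-1)$, and let $\eta$ be the polynomial in the $a_{k,j}$ that expresses the Chern class $c_d$ in terms of \eqref{e: ch}. We will exhibit a family of stable bundles on $C$ for which $\eta \ne 0$.

A general stable bundle $E_0$ of rank $N$ and degree $1 + n(g-1)$ on $C$ has the property that
\[ \mu(E_0) - \mu(A_0) \geq (1 - a/N)(g-1) \]
for every subbundle $A_0$ of rank $0 < a < N$, where $\mu$ denotes the slope \cite{lange}. Fix distinct points $x_1, \dots, x_{g-1} \in C$. For each choice of subspaces $S_i \subset E_0|_{x_i}$ of codimension $n$, let
\[ E = \ker \Big( E_0 \to \bigoplus_i E_0|_{x_i}/S_i \Big). \]
This bundle has degree one. If $A \subset E$ has rank $0 < a < N$ and saturation $A_0 \subset E_0$, then $\deg A \leq \deg A_0 - (g-1)\max(0, a+n-N)$. Hence
\[ \mu(E) - \mu(A) \geq (g-1) \left( \frac{N-a-n}{N} + \frac{\max(0,a+n-N)}{a} \right) \geq 0. \]
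Since the rank and degree of $E$ are coprime, $E$ is stable.

We obtain a family $\E$ over a product of $g-1$ Grassmannians, which carries tautological bundles $\mathcal{S}_i$ of rank $N-n$. Up to constants, $\ch(\E)/[pt]$ vanishes and $\ch(\E)/[C] = \sum_i \ch(\mathcal{S}_i)$. Thus
\[ \eta = c_d \Big( \bigoplus_i \mathcal{S}_i^{\oplus n} \Big) = \prod_i c_{N-n}(\mathcal{S}_i)^n. \]
Up to sign this is the class of a point, because $n$ general hyperplanes contain a unique common subspace of codimension $n$.

By Corollary \ref{c: transfer}, our bundle on $R_X$ has $c_d \ne 0$. Its rank is therefore at least $d$:
\[ N(h-1) + n \geq n(N-n)(g-1). \]
Divide by $N$ and let $N \to \infty$.
\end{proof}

\section{The genus bound}\label{s: bound}

We obtain Theorem \ref{t: bound} by applying Theorem \ref{t: kneser} in a large finite cover.

\begin{proof}[Proof of Theorem \ref{t: bound}]
Let $\epsilon_i \ne 0$ be the exponent sum of $t_i$ in $w$, and let $\epsilon = \sum \epsilon_i$. Choose a finite quotient $\bar G$ of $G$. Let $\gamma \in \bar G$ be the image of $w$ and $o$ its order. By residual finiteness, we may take $o$ as large as we like. For a large integer $q$, let $A = \bar G \times \langle z \mid z^q \rangle$, and map $\Gamma$ onto $A$ by sending each $t_i$ to $z$.

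Model $K(\Gamma,1)$ by joining the base point of a $K(G,1)$ to each of $k$ circles by an edge. In the cover with deck group $A$, collapse to a point each component of the preimage of $K(G,1)$ and of the circles. The result is a connected graph $\G$ whose edges are indexed by the pairs $(i,a)$, $1 \leq i \leq k$, $a \in A$. The lift of the letter $t_i$ that begins at $a$ runs out along $(i,a)$ and back along $(i,az)$. Write $w_a$ for the lift of $w$ that begins at $a$. These paths join into $b$ closed curves, where $b \leq |A|/o$. Attach a sphere with $b$ holes to $\G$ along these curves, and call the result $X$. It has a cell structure with a single 2-cell.

{\em A closed surface.} The induced cover $\widetilde S$ of $S$ maps to $\G$. Its boundary covers each of the $b$ curves with total degree $n$, and its other boundary circles map to points. Cap the latter with disks. Join the circles over each curve to $n$ circles of degree one, using a cover of an annulus with at most $n$ simple branch points. Then attach $n$ copies of the sphere with $b$ holes. We obtain a closed oriented surface $\Sigma$ with
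\[ -\chi(\Sigma) \leq -|A|\chi(S) + 2nb. \]
It covers the 2-cell of $X$ with degree $n$, so $H_2(X) \cong \Z$, and each of its components has positive degree. Let $r$ be the rank of the cup product on $H^1(X)$; we will see that it is large. Theorem \ref{t: kneser}, applied to each component, gives
\begin{equation}\label{e: cover}
-|A|\chi(S) + 2n|A|/o \geq n(r-2).
\end{equation}

{\em The cup product.} Regard a complex 1-cochain on $\G$ as a 1-form that is constant on each edge. Suppose that $\alpha$ and $\beta$ have zero period on each of the $b$ curves. Then they define classes in $H^1(X;\C)$. Choose a primitive of $\alpha$ along each curve, and let $\psi(a)$ be its value at the start of $w_a$. By Stokes' theorem,
\begin{equation}\label{e: cup}
\langle \alpha \cup \bar\beta, [X] \rangle = \sum_{a \in A} \psi(a) \, \overline{\beta(w_a)} + \sum_{a \in A} \int_{w_a} \alpha \bar\beta,
\end{equation}
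where the last term denotes the iterated integral. This pairing is invariant under $z$, so the eigenspaces of $z$ are orthogonal.

Fix $\lambda$ with $\lambda^q = 1$, and consider the cochains with $\alpha(i,az) = \lambda \, \alpha(i,a)$. Restriction to $a \in \bar G$ identifies them with $\C[\bar G]^k$. Write $\del_\lambda \alpha \in \C[\bar G]$ for the function $a \mapsto \alpha(w_a)$. Each letter $t_i^{\pm 1}$ contributes a multiple of $1 - \lambda^{\pm 1}$ to it. Hence $\del_\lambda$ is a matrix of Laurent polynomials in $\lambda$, independent of $q$, that vanishes at $\lambda = 1$.

Let $R$ denote right translation by $\gamma$ on $\C[\bar G]$. Let $\pi$ be the projection onto the orthogonal complement of its fixed space, which has codimension $|\bar G|/o$. On the subspace where $\del_\lambda \alpha = \pi \del_\lambda \alpha$, the periods vanish and we may take
\[ \psi = (\lambda^\epsilon R - 1)^{-1} \pi \del_\lambda \alpha, \]
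provided that $\lambda^\epsilon R - 1$ is invertible on the image of $\pi$. This proviso excludes finitely many $\lambda \in \C$, and it does not exclude $\lambda = 1$.

Substitute this formula into \eqref{e: cup}, replace $\bar\lambda$ by $\lambda^{-1}$, and divide by $q$. The resulting expression makes sense on all of $\C[\bar G]^k$. It is given by a matrix $\Omega_\lambda$ of rational functions of $\lambda$ that do not depend on $q$. Consider its behavior near $\lambda = 1$. The first sum in \eqref{e: cup} vanishes to second order. So does each term of the iterated integral that involves two different letters of $w$. The iterated integral over a single letter $t_i^{\pm 1}$ that begins at $a$ equals $(1 - \lambda^{\mp 1}) \, \alpha(i,a) \overline{\beta(i,a)}$. Therefore,
\[ \Omega_\lambda = (\lambda - 1) \cdot \mathrm{diag}(\epsilon_1, \dots, \epsilon_k) + O\big((\lambda-1)^2\big), \]
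and $\det \Omega_\lambda$ does not vanish identically.

It follows that $\Omega_\lambda$ is defined and non-singular for all but $c$ values of $\lambda$, where $c$ does not depend on $q$. Restriction to a subspace of codimension at most $|\bar G|/o$ lowers its rank by at most $2|\bar G|/o$. Thus
\[ r \geq (q-c) \, |\bar G| \, (k - 2/o). \]
Insert this estimate into \eqref{e: cover}, divide by $|A| = q|\bar G|$, and let $q \to \infty$ to obtain $-\chi(S) \geq n(k - 4/o)$. Finally, let $o \to \infty$.
\end{proof}

\section{Great webs}\label{s: webs}

The result of this section is due to Gordon-Luecke for a connected surface \cite{gl:complement, gl:tori}, and Zufelt records the extension to a disconnected one \cite{zufelt}. Since we depend on the exact count in that case, we include a proof. It is a condensed form of the argument in \cite{gl:complement}.

Let $P \subset M$ be a properly embedded orientable surface whose components all have non-empty boundary, of integral slope. Gabai's thin position argument \cite[\S 4]{gabai} provides a sphere $\widehat Q \subset S^3$ that meets $K$, for which $Q = \widehat Q \cap M$ has the following properties. It is transverse to $P$, each circle of $\del Q$ meets each circle of $\del P$ once, and no arc of $P \cap Q$ is boundary-parallel in $P$.

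Call the points of $K \cap \widehat Q$ {\em vertices} and the arcs of $P \cap Q$ {\em edges}. They form a graph in $\widehat Q$, which we regard as a plane graph by deleting a point. Orient $K$ and $\widehat Q$, so that each vertex has a sign. A set $W$ of vertices is {\em coherent} if its members have the same sign. A {\em ghost} of $W$ is an edge with exactly one end in $W$, and $\mathrm{gh}(W)$ denotes the number of ghosts.

\begin{defin}
A {\em great web} is a non-empty connected subgraph, induced by a coherent set of vertices, whose bounded faces contain no vertices.
\end{defin}

\begin{prop}\label{p: web}
There exists a great web with at most $-\chi(P)$ ghosts.
\end{prop}

Let $L$ be a non-empty set of vertices. It cuts $K$ into {\em $L$-intervals}, and a {\em flow} on $L$ is a choice of orientation for each of them. The edges with an end in $L$ cut $P$ into {\em $L$-faces}. The boundary of an $L$-face alternates between sides of edges and {\em corners}, which are arcs of $\del P$. Each corner runs parallel to part of an $L$-interval, so a flow orients it. A disk $L$-face is {\em directed} if its corners all point the same way around it. The flow is {\em admissible} if no disk $L$-face is directed.

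\begin{lem}\label{l: parry}
The set of all vertices carries an admissible flow.
\end{lem}

\begin{proof}
We use Parry's theorem \cite{parry}. Suppose that a set of vectors $a \in \Z^r$, each with $\sum |a_i| \geq 2$, contains for every $\varepsilon \in \{\pm 1\}^r$ a vector with $\varepsilon_i a_i \geq 0$ for all $i$. Then the quotient of $\Z^r$ by the span of some subset has non-trivial torsion.

The corners of a face all lie on one side of $\widehat Q$, so we may treat the two sides separately. Fix a side. Let $H$ be the union of the ball on the other side with neighborhoods of the $r$ arcs of $K$ on this side, so that $H_1(H) = \Z^r$. Suppose that every orientation of these arcs has a directed face. A disk face has at least two corners, so Parry's theorem yields disk faces whose boundaries span a subgroup of $H_1(H)$ with torsion in its quotient. Cut these faces along any circles of $P \cap Q$, and attach their outermost pieces to $H$. The additional boundary circles lie on the ball, so they contribute only a free summand to the first homology. We obtain a compact polyhedron in $S^3$ with torsion in $H_1$, contrary to Alexander duality.
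\end{proof}

Let $\tau$ be an admissible flow on $L$, and let $A, C \subset L$ be its sets of sinks and sources. Call a side of an edge a {\em sink side} if both adjacent corners point toward it, and a {\em source side} if both point away. Let $F$ be an $L'$-face for some $L' \subset L$. We use the following counts, together with their counterparts for $C$:
\begin{itemize}
\item $s_A$ is the number of sink sides in $\del F$;
\item $n_A$ is the number of times a sink occurs in the interior of a corner of $F$;
\item $e_A$ is the number of edges interior to $F$ with both ends in $A$.
\end{itemize}

\begin{lem}\label{l: index}
We have $\mathrm{gh}(A) + \mathrm{gh}(C) \leq -2\chi(P)$. If $A = C = \emptyset$, then at most $-\chi(P)$ of the edges with an end in $L$ join vertices of opposite sign. If $F$ is a disk, then
\begin{equation}\label{e: index}
1 + n_A \leq s_C + e_A + e_C \quad \text{and} \quad 1 \leq s_A + e_A.
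\end{equation}
\end{lem}

\begin{proof}
Allow also $F = P$, with $s_A = s_C = 0$. Suppose that $e$ edges cut $F$ into $L$-faces, whose Euler characteristics then sum to $\chi(F) + e$. Every disk $L$-face has a sink side and a source side, so there are at least $2\chi(F) + 2e$ such sides in all. An edge contributes at most two of them. It contributes just one if exactly one of its ends lies in $A \cup C$, and none if it joins $A$ to $C$. Hence
\[ 2\chi(F) + (n_A - 2e_A) + (n_C - 2e_C) \leq s_A + s_C. \]
For $F = P$ this is the first assertion. If $A = C = \emptyset$, then an edge between vertices of opposite sign contributes nothing, and the same count gives the second. Sinks and sources alternate around $\del F$, so $s_A + n_A = s_C + n_C$. For a disk this yields the first inequality in \eqref{e: index}. By symmetry $1 + n_C \leq s_A + e_A + e_C$, which implies the second.
\end{proof}

Orient $\del F$. The {\em character} of a point where a corner meets $Q$ is the sign of the intersection. It equals the sign of the vertex where $\del F$ runs along $K$, and the opposite sign where $\del F$ runs against $K$. The {\em parity rule} states that the two ends of an edge have opposite characters.

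Suppose that $C \ne \emptyset$, and let $L_0 \subset L$ be a set, possibly empty, whose neighbors all lie in $L_0 \cup C$. Each $(L_0 \cup C)$-interval has at most one sink in its interior. Fix a sign $\eta$, and define a flow $\tau'$ on $L_0 \cup C$ as follows. An interval with an interior sink points along $K$ if that sink has sign $\eta$, and against $K$ otherwise. Every other interval keeps its orientation. We call $\tau'$ the {\em $\eta$-derivative of $\tau$ relative to $L_0$}.

\begin{lem}\label{l: derivative}
The flow $\tau'$ is admissible.
\end{lem}

\begin{proof}
Suppose that $F$ is directed for $\tau'$. The sinks of $\tau$ inside its corners all have the same character, so $e_A = 0$. By \eqref{e: index}, $\del F$ has a sink side for $\tau$. This edge has no end in $C$, so it has one end in $L_0$, and therefore both. The two adjacent intervals have no interior sources and point toward these ends, so they have no interior sinks. They keep their orientations, and $F$ is not directed after all.
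\end{proof}

\begin{lem}\label{l: restrict}
Suppose that $C \ne \emptyset$. Then there exists a non-empty coherent set $W \subset L$ with $\mathrm{gh}(W) \leq -\chi(P)$ and the following property: every non-empty $L_0 \subset L$ whose neighbors all lie in $L_0 \cup W$ carries an admissible flow.
\end{lem}

\begin{proof}
Let $\tau_0$ be $\tau$ or its reverse, and let $\tau_{i+1}$ be the $\eta_i$-derivative of $\tau_i$ relative to $\emptyset$. Write $A_i$ and $C_i$ for the sinks and sources of $\tau_i$. We can interchange these two sets by altering the preceding choice of sign. If either fails to be coherent, arrange that $A_i$ does. Then $\tau_{i+1}$ again has a source, and it is a flow on a smaller set. We therefore reach a stage $j$ at which $A_j$ and $C_j$ are both coherent. By Lemma \ref{l: index}, we can arrange that $W = C_j$ has at most $-\chi(P)$ ghosts.

Given $L_0$, let $\tau'_0 = \tau_0$, and let $\tau'_{i+1}$ be the $\eta_i$-derivative of $\tau'_i$ relative to $L_0$. We claim that the sinks and sources of $\tau'_i$ satisfy
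\[ C_i \subset C'_i \quad \text{and} \quad A'_i - L_0 \subset A_i \qquad (i \leq j). \]
Since $W \subset C_i$, the first inclusion ensures that each derivative is defined. Assume the claim for $i$. Let $c \in C_{i+1}$. An $(L_0 \cup C'_i)$-interval adjacent to $c$ either keeps its orientation, or else it contains the same sink as the adjacent $C_i$-interval and receives the same orientation as that interval. In both cases it points away from $c$, so $c \in C'_{i+1}$. Next let $a \in A'_{i+1} - L_0$. Then $a \in C'_i$, so both intervals adjacent to $a$ contain interior sinks of $\tau'_i$, and these lie in $A_i$. Between them lies a point of $C_i$, which can only be $a$. Hence $a \in A_{i+1}$, and the claim follows.

From now on we use only the admissible flow $\tau'_j$. The vertices of $W$ are sources, and we may suppose them positive. The sinks outside $L_0$ have a common sign $\alpha$. An {\em origin} of an interval or corner is an interior source, or an endpoint from which the flow enters it. The number of origins exceeds the number of interior sinks by one. Define a flow on $L_0$ by pointing an $L_0$-interval along $K$ if and only if it has a positive origin.

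Suppose that a disk $L_0$-face $F$ is directed for this flow, and orient $\del F$ accordingly. Each corner of $F$ is either a whole $L_0$-interval or has an endpoint in $W - L_0$. Such an endpoint is a positive origin of both the corner and its interval. So if a corner runs along $K$, then it has an origin of character $+$, and its interior sinks have character $\alpha$. If it runs against $K$, then all of its origins have character $+$, and its interior sinks have character $-\alpha$. Thus the origins of character $-$ are no more numerous than the interior sinks of character $\alpha$. By the parity rule, there are at least $s_C + e_C$ origins of character $-$ and at least $e_A$ interior sinks of character $-\alpha$. Hence $s_C + e_C + e_A \leq n_A$, contrary to \eqref{e: index}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p: web}]
Call $L$ {\em closed} if it is the set of all vertices, or else it is the set of vertices in a bounded face of a connected coherent subgraph and includes a vertex of the opposite sign. A subgraph with vertices in a closed set $L$ encloses only vertices of $L$. By Lemma \ref{l: parry}, there is a minimal closed set $L$ that carries an admissible flow.

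Suppose that the flow has no source. Delete all edges that join vertices of opposite sign. Some component of what remains lies in $L$, and an innermost such component is a great web. It has at most $-\chi(P)$ ghosts by Lemma \ref{l: index}.

Otherwise, take $W$ from Lemma \ref{l: restrict}, and let $W_1$ be a component of the subgraph that it induces. By that lemma and the minimality of $L$, every vertex enclosed by $W_1$ has the same sign as $W_1$. Adjoining these vertices to $W_1$ creates no new ghosts. An innermost component of the resulting induced subgraph is the desired great web.
\end{proof}

\section{Scharlemann faces}\label{s: faces}

For the rest of the proof, suppose that $Y = K_p$ has the form \eqref{e: three}. We choose a pair of reducing spheres and examine a great web against them. Parts (1) and (2) of Proposition \ref{p: structure} below appear, for a similar choice of spheres, in \cite{zufelt} and \cite{howie:three}. We also need part (3), and we derive all three from one lemma. That lemma adapts the argument of Hoffman \cite{hoffman}, as simplified by Lee-Oh-Teragaito \cite{lot}.

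\subsection{Two spheres.}
A sphere $S \subset Y$ partitions the three summands into two sets. It therefore has a {\em class} $[S] \in (\Z/2)^3/(1,1,1)$. The non-zero classes are $[L_1]$, $[L_2]$, and $[Z]$. If three disks share their boundary and have disjoint interiors, then the classes of the three spheres they form sum to zero. For a surface $S$ transverse to $K^*$, write $|S|$ for the number of points of $S \cap K^*$.

Set $\W_1 = 0$, and choose a sphere $S_1$ with $[S_1] \notin \W_1$ to minimize $m_1 = |S_1|$. Set $\W_2 = \langle [S_1] \rangle$, and choose $S_2$ with $[S_2] \notin \W_2$ to minimize $m_2 = |S_2|$. Thus
\begin{equation}\label{e: min}
|S| < m_i \implies [S] \in \W_i.
\end{equation}
Since $M$ is irreducible, $m_i \geq 2$.

We may take $S_1$ and $S_2$ disjoint. To see this, choose $S_2$ to meet $S_1$ in as few circles as possible. If there are any, then among the disks they bound in either sphere, select an innermost one $E$ with $|E|$ least, and in $S_1$ if possible. If $E \subset S_1$, then compressing $S_2$ along $E$ yields two spheres, one of which is a better choice of $S_2$. Otherwise, compressing $S_1$ along $E$ contradicts \eqref{e: min}.

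The complement of $S_1 \cup S_2$ has three components, each a punctured copy of one summand. Put $P_i = S_i \cap M$, $P = P_1 \cup P_2$, and $m = m_1 + m_2$. Choose $Q$ for $P$ as in Section \ref{s: webs}. By \eqref{e: min}, $P$ is incompressible, so we may assume that no circle of $P \cap Q$ bounds a disk in $Q$.

\subsection{Winding numbers.}
Let $\Lambda$ be a great web, and let $P'$ be one of $P_1$, $P_2$, and $P$. Write $\Lambda(P')$ for the graph formed by the vertices of $\Lambda$ and its edges that lie in $P'$. A {\em face} of $\Lambda(P')$ now means a bounded complementary region that is a disk. Its interior misses $P'$.

The knot $K^*$ meets the corresponding spheres in $m'$ points, which we call {\em labels} and index in order by $\Z/m'$. Let $u_x$ be the meridian disk at the label $x$. Let $h_x$ be the arc of $K^*$ from $x$ to $x+1$, and let $H_x$ be the part of the surgery solid torus around it. Each label occurs once at each vertex. Since $\Lambda$ is coherent, an edge joins two labels at which $K^*$ crosses the same sphere in opposite directions. For the same reason, we can orient the boundary of each face so that each of its corners runs forward along some $h_x$. A {\em Scharlemann face} is one whose corners all run along the same arc.

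Suppose that a side of an edge leads from a corner $h_a$ to a corner $h_b$. We say that it {\em covers} the labels passed in moving backward from $h_a$ to $h_b$, namely $a, a-1, \dots, b+1$, or none if $a = b$. The two sides of an edge with labels $x$ and $x'$ lead from $h_{x-1}$ to $h_{x'}$ and from $h_{x'-1}$ to $h_x$. Together they cover every label once, except for $x$ and $x'$, which they do not cover. The sides of a face $f$ cover all labels equally often, say $\wind(f)$ times, and $\wind(f) = 0$ exactly when $f$ is a Scharlemann face. For a set $\F$ of faces, put
\[ \Delta(\F) = \sum_{f \in \F} (\wind(f) - 1). \]

An {\em $x$-polygon} is a bounded disk region of the subgraph of edges that have the label $x$. If $e$ further edges cut it into a set $\F$ of $e+1$ faces, then $x$ is covered $e$ times, so
\begin{equation}\label{e: polygon}
\Delta(\F) = -1.
\end{equation}
In particular, an $x$-polygon contains a Scharlemann face. Call the label $x$ {\em free} if no ghost leaves $\Lambda$ at $x$. In that case each component of the subgraph has as many edges as vertices, and an innermost component bounds an $x$-polygon.

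\begin{lem}\label{l: scharlemann}
We can index the lens spaces so that the following hold. A Scharlemann face of $\Lambda(P_i)$ has $l_i$ corners, and all such faces run along the same arc. If this arc is $h_0$, then the edges of such a face cut $S_i - (u_0 \cup u_1)$ into $l_i$ regions, each of which contains at most $m_i/2 - 1$ labels.
\end{lem}

\begin{proof}
Let $f$ be a Scharlemann face of $\Lambda(P_i)$ with $l$ corners along $h_0$. Then $N(S_i \cup H_0 \cup f)$ is a twice-punctured manifold $L$ with $\pi_1(L) \cong \Z/l$. One of its boundary spheres is parallel to $S_i$, and the other meets $K^*$ in $m_i - 2$ points. By \eqref{e: min}, $[L] \in [S_i] + \W_i$.

Proposition \ref{p: web}, applied to $P_1$ alone, gives a great web with at most $m_1 - 2$ ghosts. It has a free label and hence a Scharlemann face. So $[S_1]$ is the class of a lens space, which we name $L_1$. It follows that $L = L_i$ in general. Two Scharlemann faces along different arcs would give in the same way a connected summand with first homology $(\Z/l_i)^2$, whereas $H_1(Y)$ is cyclic.

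Finally, suppose that a region contains $j$ labels, and let $D$ be its complement in $S_i$. Then $N(D \cup H_0 \cup f)$ is a once-punctured $L_i$, and its boundary meets $K^*$ in $2(m_i - 2 - j) + 2$ points. Since $[L_i] \notin \W_i$, this number is at least $m_i$.
\end{proof}

The edges of a Scharlemann face of $\Lambda(P)$ all lie in one sphere $S_i$, so it is also a Scharlemann face of $\Lambda(P_i)$. We say that it {\em belongs} to $S_i$.

\begin{lem}\label{l: cluster}
Let $\F$ be a set of faces of $\Lambda(P')$, where $m' \geq 4$. Suppose that the Scharlemann faces in $\F$ all run along the same arc, and that each of their edges borders a second face in $\F$. Then $\Delta(\F) \geq 0$.
\end{lem}

\begin{proof}
The assertion is clear if $\F$ contains no Scharlemann face. Otherwise, let $h_0$ be the arc, with ends on $S_i$. We {\em mark} some edges of each Scharlemann face in $\F$. If $u_2 \subset S_i$, mark the two edges that bound the region containing $u_2$. If not, mark them all. Form a graph with a node for each face in $\F$ and an arc for each marked edge.

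The far side of a marked edge leads from $h_{-1}$ to $h_1$, and it covers every label but $0$ and $1$. So in each component of the graph, the winding numbers sum to at least the number of arcs. Suppose that $\Delta(\F) < 0$. Then some component is a tree in which these far sides account for all of the winding. It has more than one node, since a Scharlemann face has marked edges and any other face has $\wind \geq 1$.

Let $\phi$ be a face in the tree that is not a Scharlemann face. Its unmarked sides cover no label other than $0$ and $1$, and it lies on the opposite side of $S_i$ from $h_0$. Hence its corners run along $h_{-1}$ and $h_1$ only, and all of its edges between $u_0$ and $u_1$ are marked. It also has a side leading from $h_1$ to $h_{-1}$, and so an edge between $u_2$ and $u_{-1}$. Call such a face {\em two-cornered}.

{\em Case 1: $u_2$ lies in the other sphere $S_j$.} Then so does $u_{-1}$, and the corners of a two-cornered face alternate between $h_{-1}$ and $h_1$. The boundaries of these faces are disjoint curves on the torus obtained by tubing $S_i \cup S_j$ along $H_{-1}$ and $H_1$, and they cross its meridian coherently. So they all have the same number of marked edges. A leaf of the tree is a two-cornered face, so this number is one. Thus a Scharlemann face has a bigon attached to each of its edges. The union is a Scharlemann face of $\Lambda(P_j)$ with $l_i \ne l_j$ corners, contrary to Lemma \ref{l: scharlemann}.

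{\em Case 2: $u_2 \subset S_i$.} The tree consists of $r \geq 1$ Scharlemann faces and $r+1$ two-cornered faces, joined by $2r$ marked edges. The Scharlemann faces have parallel boundaries on the torus obtained by tubing $S_i$ along $H_0$, so their edges recur periodically around $u_0$. We may therefore index these faces $f_1, \dots, f_r$ so that the marked edges occur in the order
\[ a_1, \dots, a_r, b_1, \dots, b_r, \]
where $a_j$ and $b_j$ are the edges of $f_j$, and $u_{-1}$ and $u_2$ lie between $a_r$ and $b_1$.

For $1 \leq j \leq r+1$, consider the block of $r$ consecutive terms that starts with the $j$-th term. It omits only $r$ marked edges, so it contains all the marked edges of some two-cornered face $\phi_j$. Now $\phi_1$ has an $a$-edge and $\phi_{r+1}$ has none. Hence, for some $j$, the faces $\phi = \phi_j$ and $\phi' = \phi_{j+1}$ have different numbers of $a$-edges. All of their edges lie in a disk $D \subset S_i$, namely a neighborhood of $u_0$, $u_1$, and the region of $f_j$ between $a_j$ and $b_j$ that contains $u_2$. By Lemma \ref{l: scharlemann}, $|D| \leq m_i/2 + 1$.

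Tube $D$ along $H_{-1}$ and $H_1$ to get a surface $D^+$ of genus two, in which $\del \phi$ and $\del \phi'$ are disjoint non-separating curves. We claim that they do not cobound an annulus in $D^+$. The circles $\del u_{-1}, \dots, \del u_2$ meet both curves coherently, so they would cut such an annulus into rectangles. These would match the marked edges of $\phi$ with those of $\phi'$. No rectangle can match an $a$-edge with a $b$-edge, because $u_2$ lies between them in $D$. This contradicts the choice of $\phi$ and $\phi'$, and proves the claim.

Compress $D^+$ along $\phi$ and $\phi'$. By the claim, the component that contains $\del D$ is a disk $D'$, and $|D'| \leq |D| - 4$. Push its interior off $S_i$. The spheres $D \cup D'$ and $(S_i - D) \cup D'$ meet $K^*$ in at most $m_i - 2$ and $m_i - 4$ points, respectively, and their classes sum to $[S_i]$. This contradicts \eqref{e: min}.
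\end{proof}

\subsection{The structure of the web.}
By Proposition \ref{p: web}, we may now fix a great web $\Lambda = \Lambda(P)$ with at most $m - 4$ ghosts. Let $V$ be its number of vertices.

\begin{prop}\label{p: structure}
The web $\Lambda$ has the following properties.
\begin{enumerate}
\item Each $\Lambda(P_i)$ has a Scharlemann face. The four labels on the edges of these faces are free, and every other label has exactly one ghost.
\item Every Scharlemann face of $\Lambda(P_i)$ is a face of $\Lambda$.
\item There exist Scharlemann faces $f_1$ and $f_2$, belonging to $S_1$ and $S_2$, and edges $e_i \subset \del f_i$, such that at most one other face of $\Lambda$ is incident to $e_1$ or $e_2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x$ be a free label on $S_i$. An $x$-polygon contains a Scharlemann face of $\Lambda(P_i)$. If $x$ were not an end of its arc, then we would have $m_i \geq 4$, and the edges of every Scharlemann face in the polygon would be interior to the polygon. Lemma \ref{l: cluster} would contradict \eqref{e: polygon}. So each sphere has at most two free labels. There are at most $m - 4$ ghosts, and the assertion follows.

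(2) A Scharlemann face $f$ of $\Lambda(P_i)$ is an $x$-polygon for either of its labels $x$. Suppose that edges of the other surface $P_j$ subdivide it. Then each Scharlemann face of $\Lambda$ inside $f$ belongs to $S_j$ and has its edges interior to $f$. Lemma \ref{l: cluster}, now with $P' = P$, again contradicts \eqref{e: polygon}.

(3) Let $E$ be the number of edges of $\Lambda$, and let $\F$ be the set of all $E - V + 1$ faces. A free label occurs on $V$ edges, so it is covered at most $E - V$ times. Hence $\Delta(\F) < 0$. Suppose that (3) fails. Then every edge of a Scharlemann face borders a second face, and no face is adjacent to Scharlemann faces belonging to both spheres. Let $\F_1$ consist of the Scharlemann faces belonging to $S_1$ and the faces adjacent to them. Lemma \ref{l: cluster} applies to both $\F_1$ and $\F - \F_1$. This gives $\Delta(\F) \geq 0$, a contradiction.
\end{proof}

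\section{Three summands}\label{s: three}

We now assemble a $w$-surface from the web.

\begin{prop}\label{p: surface}
Suppose that \eqref{e: three} holds. Then there exist an element $w \in \pi_1(Z) * \Z * \Z$, non-trivial in each factor, and a $w$-surface $S$ of degree $n \geq 1$ with $-\chi(S) \leq 2n - 1$.
\end{prop}

\begin{proof}
Take $f_i$ and $e_i$ from Proposition \ref{p: structure}, and set $n = V - 1$. The corners of $f_i$ lie at distinct vertices, so $V \geq l_i \geq 2$.

{\em Drilling.} The face $f_i$ lies in the component of $Y - (S_1 \cup S_2)$ that is a punctured $L_i$. Push $S_i$ slightly into this component, and tube it along the arc of $f_i$. After we cap off the boundary spheres, the result is a Heegaard torus $T_i$ for $L_i$ with meridian disk $f_i$. The corners of $f_i$ cut the tube into $l_i$ strips, and one of these contains at most $V/l_i - 1$ other corners at vertices of $\Lambda$. Let $J_i \subset T_i$ be a curve, disjoint from $K^*$, that crosses this strip and then returns alongside $\del f_i$, meeting $\del f_i$ once. It is a core of $L_i$. It meets at most $V/l_i$ faces of $\Lambda$, and $f_i$ is among them. Since $1/l_1 + 1/l_2 < 1$, at most $n$ faces meet $J = J_1 \cup J_2$.

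We have $\pi_1(Y - J) \cong \pi_1(Z) * \Z * \Z$, and a loop that does not cross $S_1 \cup S_2$ is conjugate into a factor. Let $w$ be the class of $K^*$. Since $K^*$ has a surgery to $S^3$, it normally generates $\pi_1(Y)$. So it projects non-trivially to each of $\pi_1(Z)$, $\Z/l_1$, and $\Z/l_2$. Hence $w$ is non-trivial in each factor.

{\em Regluing.} Delete $e_1$ and $e_2$ from $\Lambda$. By Proposition \ref{p: structure}(1), the remaining edges have exactly $n$ ends with each label, so they number $mn/2$. For each $x$, match the ends labeled $x$ with those labeled $x+1$, as follows. First match the ends that lie at the same vertex. Either nothing is left over or one end of each kind is, and in the latter case we match these two. The matchings define an $n$-fold cover $\widetilde K \to K^*$, whose points over the label $x$ are the ends labeled $x$.

Form an oriented surface from $\widetilde K \times [0,1]$ by attaching one band to $\widetilde K \times \{1\}$ for each remaining edge. Map it to $Y - J$ by projecting $\widetilde K \times [0,1]$ to $K^*$ and sending each band along its edge, extended to $K^*$ within $S_1 \cup S_2$. With the appropriate orientation, the circles of $\widetilde K \times \{0\}$ represent positive powers of $w$ whose exponents sum to $n$. Every other boundary circle stays in the closure of one component of $Y - (S_1 \cup S_2)$, so it is conjugate into a factor.

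Each face of $\Lambda$ that is not incident to $e_1$ or $e_2$ gives rise to one of these circles, since its corners survive in the matchings. If the face also misses $J$, use it to cap off the circle. The result is a $w$-surface $S$ of degree $n$.

The web has $mn/2 + 2$ edges and $n+1$ vertices, so it has $mn/2 + 2 - n$ faces. We discarded at most $n$ of them for meeting $J$, including $f_1$ and $f_2$. By Proposition \ref{p: structure}(3), we discarded at most one more. Therefore,
\[ -\chi(S) \leq mn/2 - (mn/2 + 1 - 2n) = 2n - 1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: main}]
Surgery along the unknot is prime, so it suffices to rule out \eqref{e: three}. Put $G = \pi_1(Z)$. By geometrization \cite{mt}, $Z$ is either aspherical or the Poincar\'e sphere.

If $Z$ is aspherical, then $G$ is torsion-free, and it is residually finite \cite{hempel}. The element $w$ of Proposition \ref{p: surface} then satisfies the hypothesis of Theorem \ref{t: bound} with $k = 2$. Thus $2n \leq -\chi(S) \leq 2n-1$, which is absurd.

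If $Z$ is the Poincar\'e sphere, with either orientation, then $K_p$ is an L-space \cite{os:lens}. Hence $K$ is fibered \cite{ghiggini, ni}, and $2g(K) - 1 \leq |p|$ \cite{kmos, os:rational}. The commutator subgroup of $\pi_1(M)$ is then free of rank $2g(K)$, and it surjects onto the commutator subgroup of $\Z/l_1 * \Z/l_2 * G$. The latter has index $|p|$, and by Kurosh's theorem it is the free product of a free group with $|p|$ copies of $G$. Since $G$ is not cyclic, Grushko's theorem gives $2|p| \leq 2g(K) \leq |p| + 1$. This is impossible, as $|p| = l_1 l_2 \geq 6$.
\end{proof}

\section{Concluding remarks}\label{s: conclusion}

\subsection{The cabling conjecture.}
Our argument does not decide the cabling conjecture. When there are two summands, drilling leaves a group of the form $G * \Z$. Theorem \ref{t: bound} then gives at best $-\chi(S) \geq n$, and the surface built from a great web need not violate this bound. By Corollary \ref{c: main} and \cite{greene}, what remains is the case of a lens space summed with a single irreducible manifold that is not a lens space.

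\subsection{Normal generation.}
Howie proved that a free product of three non-trivial cyclic groups is not the normal closure of one element \cite{howie:sw}. The same statement for $\Z/l_1 * \Z/l_2 * G$, with $G$ an arbitrary non-trivial group, would imply Theorem \ref{t: main}. We do not prove it. Normal generation alone yields planar surfaces whose boundaries involve both $w$ and $w^{-1}$. We rely on the embedding of $K$ in $S^3$ to find one in which only positive powers occur.

\subsection{Torsion.}
The hypothesis of infinite order in Theorem \ref{t: bound} is necessary. If $g \in G$ has finite order $o \geq 2$, then a cover of the sphere with $k+2$ holes, capped off along its boundary circles over $g$, shows that the word $g t_1 \cdots t_k$ admits surfaces with $-\chi(S) = n(k - 1/o)$. This is why the Poincar\'e sphere calls for a separate argument.

\end{document}
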